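\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym,url}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\g}{{\gamma}}
\newcommand{\G}{{\Gamma}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\id}{{\rm id}}
\newcommand{\proofend}{$\Box$\bigskip}
\def\proof{\paragraph{Proof.}}

\title{Horizontal curves in the space of hinges and Khanin's question on caustics of caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction} \label{intro}

An {\it oval} is a closed $C^\infty$ plane curve of positive curvature. An oval $\g$ that lies inside an oval $\G$ is a {\it caustic} of $\G$ if, at every point of $\G$, the two tangent segments to $\g$ make equal angles with $\G$. Thus a billiard trajectory in $\G$ that touches $\g$ touches it again after each reflection. We call nested ovals $\g_0,\g_1,\g_2$ a {\it Poritsky triple} if $\g_i$ is a caustic of $\g_j$ for all $i<j$.

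Three concentric circles form a Poritsky triple, and so do three confocal ellipses. H. Poritsky \cite{Po} proved a converse: if a neighborhood of the boundary of a billiard table is foliated by caustics, and each of them is a caustic of every larger one, then the table is an ellipse. See \cite{Am,Gl} for further work in this direction.

In 2019, K. Khanin asked whether two caustics are enough in this theorem, that is, whether the outer curve of a Poritsky triple must be an ellipse. The question is recorded as Problem 1 of A. Glutsyuk in the collection \cite{BFG}.

Much is known about tables with many caustics. The Birkhoff conjecture, which is Poritsky's statement without the assumption on pairs of caustics, was studied near ellipses in \cite{ADK,KS} and for centrally symmetric tables in \cite{BM}; a proof for a continuously foliated neighborhood of the boundary is given in the recent preprint \cite{OA}. These results use infinitely many caustics. Closest to our setting is the work of V. Kaloshin and C. E. Koudjinan \cite{KK}, who show the rigidity of the circle under a class of deformations preserving two rational caustics. On the other hand, every oval has infinitely many caustics by Lazutkin's theorem \cite{Laz}, so the whole content of Khanin's hypothesis is the relation between the two inner curves.

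We answer Khanin's question in the negative: {\it every triple of concentric circles is a $C^\infty$ limit of Poritsky triples in which no curve is an ellipse.} This is Theorem \ref{main} in Section \ref{must}.

Our formulation resembles that in the paper of J. Jer\'onimo-Castro and S. Tabachnikov \cite{JT} on the equitangent problem, which develops the sub-Riemannian approach to billiards of Yu. Baryshnikov and V. Zharnitsky \cite{BZ} and of J. Landsberg \cite{La}. A curve with a prescribed tangency property is regarded there as the trace of a moving polygon, that is, as a horizontal curve of a distribution on a configuration space, subject to a monodromy condition. An additional constraint is then studied by linearizing at the round solution. In \cite{JT}, a conjectural absence of resonances leads to infinitesimal rigidity. We create a resonance on purpose.

The paper is organized as follows. Our polygons are {\it hinges}, the broken lines made of two segments. In Section \ref{hinges} we define a distribution on the space of hinges, and we identify a table with a caustic with a closed horizontal curve. In Section \ref{deriv} we differentiate along such curves and find that a table has one derivative more than its caustic.

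Section \ref{res} concerns the linearized problem. We choose three circles, and a large integer $N$, so that exactly one harmonic with $N$-fold symmetry is resonant.

The monodromy in \cite{JT} is a cyclic permutation, and closing up a horizontal curve imposes finitely many conditions. Our monodromy is an irrational shift, so small divisors appear. For a shift of constant type, solving a difference equation costs exactly one derivative in $L^2$; the idea of combining this with a topological fixed point theorem is due to M. Herman \cite{He2}. In Section \ref{caus} we show that passing from $\g_2$ to $\g_0$ costs two derivatives, with a constant of order $1/N$. Returning to $\g_2$ by way of $\g_1$ regains both derivatives. In Section \ref{close} this yields finitely smooth triples, by a variant of bifurcation from a simple eigenvalue \cite{CR}.

Section \ref{smooth} shows that these triples are infinitely smooth. The reason is that four circle maps, associated with a triple, are not rotations.


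\section{A distribution on the space of hinges} \label{hinges}

Set $\nn(\varphi)=(\cos\varphi,\sin\varphi)$ and $\ee(\varphi)=(-\sin\varphi,\cos\varphi)$. We describe a convex curve by its support function $p(\varphi)$. Its points are $p\,\nn+p'\ee$, and its radius of curvature is $p+p''$.

\begin{definition} \label{hinge}
A hinge is a broken line $y_-\,x\,y_+$ that turns left at its vertex $x$ through an angle $2\delta\in(0,\pi)$. The distribution ${\cal D}$ on the 6-dimensional space ${\cal H}$ of hinges is given by three conditions: each of the points $y_\pm$ moves along its side, and $x$ moves along the exterior bisector of the hinge.
\end{definition}

The first two conditions are those imposed on framed bigons in \cite{JT}, and the third one is the condition that defines the Birkhoff distribution of \cite{BZ,La}.

Let $\ee(\varphi_\pm)$, where $\varphi_\pm=\psi\pm\delta$, be the directions of the sides, and let $\ell_\pm$ be their lengths. Write
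$$
y_\pm=p_\pm\,\nn(\varphi_\pm)+q_\pm\,\ee(\varphi_\pm),\qquad x=h\,\nn(\psi)+u\,\ee(\psi).
$$
We use $(\psi,\delta,p_\pm,q_\pm)$ as coordinates in ${\cal H}$. Since $y_\pm=x\pm\ell_\pm\ee(\varphi_\pm)$, one has
\begin{equation} \label{coord}
h=\frac{p_++p_-}{2\cos\delta},\quad u=\frac{p_+-p_-}{2\sin\delta},\quad \ell_\pm=h\sin\delta\pm(q_\pm-u\cos\delta).
\end{equation}
The equations of ${\cal D}$ are
\begin{equation} \label{pfaff}
dp_+=q_+\,d\varphi_+,\quad dp_-=q_-\,d\varphi_-,\quad dh=u\,d\psi.
\end{equation}
A curve tangent to ${\cal D}$ is called {\it horizontal}. Set $w=(\ell_--\ell_+)/(\ell_-+\ell_+)$.

\begin{lemma} \label{horiz}
Modulo the first two equations (\ref{pfaff}),
\begin{equation} \label{third}
2\cos\delta\,(dh-u\,d\psi)=\ell_+\,d\varphi_+-\ell_-\,d\varphi_-.
\end{equation}
Along a horizontal curve parameterized by $\psi$,
\begin{equation} \label{motion}
\delta'=w,\quad h'=u,\quad h+h''=\frac{2\ell_+\ell_-}{(\ell_++\ell_-)\sin\delta}.
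\end{equation}
\end{lemma}

\proof Differentiating $p_\pm=x\cdot\nn(\varphi_\pm)$ and using $dp_\pm=q_\pm d\varphi_\pm$, we obtain
$$
\pm\ell_\pm\,d\varphi_\pm=dx\cdot\nn(\varphi_\pm)=(dh-u\,d\psi)\cos\delta\pm(h\,d\psi+du)\sin\delta.
$$
The sum of these two equalities is (\ref{third}). On a horizontal curve they become $\ell_\pm(1\pm\delta')=(h+h'')\sin\delta$, which gives (\ref{motion}). \proofend

Let $\g$ have support function $p\in C^r$, $r\ge2$, with $p+p''>0$. The hinges that touch $\g$ at the points $y_\pm$ form a surface in ${\cal H}$, given by
$$
p_\pm=p(\psi\pm\delta),\qquad q_\pm=p'(\psi\pm\delta).
$$
On this surface, consider the function
\begin{equation} \label{G}
G(\psi,\delta)=(p_++p_-)\tan\delta-\int_{\psi-\delta}^{\psi+\delta}p=2h\sin\delta-\int_{\psi-\delta}^{\psi+\delta}p.
\end{equation}
The next statement is the classical string construction.

\begin{proposition} \label{string}
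The horizontal curves on this surface are the level curves $G=\lambda$, $\lambda>0$. Each of them is the graph of a $C^r$ function $\delta(\psi)$. The vertex traces a curve of positive curvature with the $C^{r+1}$ support function $h(\psi)$, and these are exactly the curves that have $\g$ as a caustic.
\end{proposition}

\proof The first two equations (\ref{pfaff}) hold on the surface. By (\ref{coord}) and (\ref{third}),
$$
dG=2\sin\delta\,(dh-u\,d\psi)=\tan\delta\,(\ell_+\,d\varphi_+-\ell_-\,d\varphi_-).
$$
This proves the first claim. Also $G_\delta=(\ell_++\ell_-)\tan\delta>0$, and $G$ runs from $0$ to $\infty$ as $\delta$ runs from $0$ to $\pi/2$, which proves the second one. By (\ref{motion}), $h'=u\in C^r$, $x=h\,\nn+h'\ee$, and $h+h''>0$. Finally, the third equation (\ref{pfaff}) is the equal angles condition in the definition of a caustic. \proofend

We write $h=S_\lambda p$ and call $\delta(\psi)$ the {\it angle function}. The formula for $dG$ shows that $\partial h/\partial\lambda=1/(2\sin\delta)$, and $S_\lambda p$ increases from $p$ to $\infty$ with $\lambda$.

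\begin{example} \label{circle}
{\rm For the circle $p=\rho$, the angle function is a constant $\delta_0$. One has $h=\rho/\cos\delta_0$, and $\lambda$ equals
$$
\lambda(\rho,\delta_0):=2\rho\,(\tan\delta_0-\delta_0).
$$
}
\end{example}

\begin{definition} \label{mono}
A caustic has monodromy $\omega$ if there exist lifts $\chi,\Psi:\R\to\R$ of orientation preserving diffeomorphisms of $\R/2\pi\Z$ such that
\begin{equation} \label{monod}
\chi(\theta\pm\omega)=\Psi(\theta)\pm\delta(\Psi(\theta)).
\end{equation}
\end{definition}

In words, the horizontal curve can be parameterized so that the front side of the hinge at time $\theta$ lies on the same tangent line as its rear side at time $\theta+2\omega$. The map $\chi$ conjugates the billiard motion on the caustic to the rotation through $2\omega$. It determines $\Psi$ and $\delta\circ\Psi$, which are the half-sum and the half-difference of $\chi(\theta\pm\omega)$.


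\section{Derivatives along horizontal curves} \label{deriv}

For a $2\pi$-periodic function $f$, let $\|f\|$ be its $L^2$ norm with respect to the normalized measure, and set
$$
|f|_s^2=\sum_{n\ne0}|n|^{2s}\,|\hat f(n)|^2.
$$
These seminorms ignore constants. The respective Sobolev spaces are denoted by $H^s$.

Let $h=S_\lambda p$, and set $P^i_\pm=p^{(i)}(\psi\pm\delta(\psi))$. By Lemma \ref{horiz},
\begin{equation} \label{prolong}
\delta'=w,\qquad (P^i_\pm)'=(1\pm w)\,P^{i+1}_\pm,
\end{equation}
where $w$ is a smooth function of $\delta,P^0_\pm,P^1_\pm$.

By an {\it expression} we mean a polynomial in the variables $P^i_\pm$, $i\ge3$, whose coefficients are smooth functions of $\delta,P^0_\pm,P^1_\pm,P^2_\pm$. Give $P^i_\pm$ the weight $i-2$; the weight of an expression is the greatest weight of its monomials. Differentiation by the rule (\ref{prolong}) raises the weight by at most one.

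\begin{lemma} \label{top}
For every $k\ge3$, there is an expression $Q_k$ of weight at most $k-3$ such that
\begin{equation} \label{topterm}
h^{(k+1)}=\frac{(1+w)^{k+1}P^k_+-(1-w)^{k+1}P^k_-}{2\sin\delta}+Q_k.
\end{equation}
This holds for $p\in H^{k+m}$, $m=0,1,\ldots$ For such $p$, one has $h\in H^{k+m+1}$, and every expression that involves only $P^i_\pm$ with $i<k$ belongs to $H^{m+1}$.
\end{lemma}

\proof By (\ref{coord}) and (\ref{motion}), $h''$ is a function of $\delta,p_\pm,q_\pm$, and
$$
\frac{\partial h''}{\partial q_\pm}=\pm\frac{2\ell_\mp^2}{(\ell_++\ell_-)^2\sin\delta}=\pm\frac{(1\pm w)^2}{2\sin\delta}.
$$
Hence (\ref{topterm}) holds for $k=2$, with $Q_2$ depending only on $\delta,P^0_\pm,P^1_\pm$. The derivative of a function of these variables has weight zero, and the formula follows by induction.

If $p\in H^{k+m}$ then $\delta\in C^{k+m-1}$, so $P^i_\pm\in H^{m+1}$ for $i<k$. Smooth functions of elements of $H^{m+1}$ lie in $H^{m+1}$ and obey the chain rule. This applies, in particular, to $h^{(k)}$. \proofend

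Fix a compact set of pairs $(\rho,\delta_0)\in(0,\infty)\times(0,\pi/2)$. We say that $(p,\lambda)$ is {\it nearly circular} if $\|p-\rho\|_{C^2}+|\lambda-\lambda(\rho,\delta_0)|$ is sufficiently small for one of these pairs. Then $\delta$ is close to $\delta_0$, the hinges stay in a compact part of ${\cal H}$, and $|w|\le1/2$. The constants in the next two lemmas are uniform on the chosen compact set.

\begin{lemma} \label{gain}
If $k\ge 3$, $p$ is smooth, and $(p,\lambda)$ is nearly circular, then
$$
|S_\lambda p|_{k+1}+\|Q_k\|+\|Q_k'\|\le C(k)\,|p|_k.
$$
\end{lemma}

\proof Each of $h^{(k+1)},Q_k,Q_k'$ is an expression of weight at most $k-2$ that vanishes for circles, that is, when $P^0_+=P^0_-$ and all other $P^i_\pm$ are zero. Therefore its free term is at most $C\|p'\|_{C^1}\le C|p|_3$.

Consider a monomial of weight $m\in[1,k-2]$. To a factor of weight $i$ we apply the Gagliardo--Nirenberg inequality \cite{Ni}
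$$
\|p^{(i+2)}\|_{L^{2m/i}}\le C\,\|p''\|_{C^0}^{1-i/m}\,|p|_{m+2}^{i/m}.
$$
The substitutions $\psi\mapsto\psi\pm\delta(\psi)$ change these norms by bounded factors. By H\"older's inequality, the $L^2$ norm of the monomial is at most $C|p|_{m+2}\le C|p|_k$. \proofend

Next we linearize at a circle. Define
$$
L_\delta f(\psi)=\frac1{2\sin\delta}\int_{\psi-\delta}^{\psi+\delta}f,\qquad\hbox{so that}\qquad L_\delta\, e^{in\psi}=\frac{\sin n\delta}{n\sin\delta}\,e^{in\psi}\quad(n\neq0).
$$

\begin{lemma} \label{linear}
Let $p=\rho+f$ and $\lambda=\lambda(\rho,\delta_0)+\mu$, and assume that $E=\|f\|_{C^{j+2}}+|\mu|$ is small. Then, with errors $O(E^2)$ in the $C^j$ norm,
\begin{align*}
S_\lambda p&=\frac{\rho}{\cos\delta_0}+\frac{\mu}{2\sin\delta_0}+L_{\delta_0}f,\\
\delta&=\delta_0+\frac{\mu+2\sin\delta_0\,L_{\delta_0}f-\big(f(\psi+\delta_0)+f(\psi-\delta_0)\big)\tan\delta_0}{2\rho\tan^2\delta_0}.
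\end{align*}
\end{lemma}

\proof Replace $(f,\mu)$ by $s(f,\mu)/E$. By the implicit function theorem, $\delta$ and $h$ are $C^{j+2}$ functions of $(\psi,s)$ for small $s$, with uniform bounds. Apply Taylor's formula in $s$, and set $s=E$. The linear term of $\delta$ comes from the first form of $G$ in (\ref{G}), since $G_\delta=2\rho\tan^2\delta_0$ for the circle. The linear term of $h$ comes from the second form, in which the variation of $\delta$ is multiplied by $2h\cos\delta-p_+-p_-=0$. \proofend


\section{Concentric circles and a resonance} \label{res}

Consider concentric circles of radii $\cos\omega<\cos\beta<1$. The angles of the pairs $(\g_0,\g_1)$, $(\g_1,\g_2)$, $(\g_0,\g_2)$ are $\alpha,\beta,\omega\in(0,\pi/2)$, where
\begin{equation} \label{pyth}
\cos\alpha\cos\beta=\cos\omega.
\end{equation}
Perturb $\g_2$, pass to its caustic $\g_0$, and return by two string constructions. In the linear approximation, this is the operator $L_\beta L_\alpha L_\omega^{-1}$, which multiplies the $n$th harmonic by
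$$
m_n=\frac{\sin\omega}{\sin\alpha\sin\beta}\cdot\frac{\sin n\alpha\,\sin n\beta}{n\sin n\omega}.
$$
One always has $m_1=m_2=1$; these harmonics correspond to translations and to confocal ellipses. We shall exclude them by symmetry and arrange that $m_N$ crosses the value $1$.

Recall that a real number $\vartheta$ is of {\it constant type} if $n\,{\rm dist}(n\vartheta,\Z)$ is bounded away from zero for $n\ge1$. Quadratic irrationals have this property.

Fix angles $\alpha_*,\beta_*,\omega_*$ satisfying (\ref{pyth}) such that $\zeta=\tan\alpha_*/\tan\beta_*$ is irrational. Such triples are dense among all solutions of (\ref{pyth}).

\begin{lemma} \label{choice}
For an infinite sequence of integers $N$, there exist an angle $\omega$ and angles $\alpha(t),\beta(t)$, continuous on a segment $I=[t_-,t_+]$, that satisfy (\ref{pyth}), tend uniformly to $\omega_*,\alpha_*,\beta_*$ as $N\to\infty$, and have the following properties:
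\begin{enumerate}
\item $\omega/\pi$ is of constant type, and there is $n_0=n_0(N)$ such that $|n\sin n\omega|\ge N/3$ for all $n\in N\Z$ with $|n|\ge n_0$;
\item $m_N(t_-)<1<m_N(t_+)$, and $|m_{lN}(t)|\le1/2$ for all $l\ge2$ and $t\in I$;
\item $N\sin N\omega$ is bounded, and $|\sin N(\alpha\pm\beta)|>1/3$ on $I$.
\end{enumerate}
\end{lemma}

\proof Let $c=\sin\omega_*/(\sin\alpha_*\sin\beta_*)$ and $\xi=(\sqrt5-1)/2$. Set
$$
a=\left\lfloor\frac{2\pi N}{\sqrt3\,c}\right\rfloor,\quad \nu=\frac1{a+\xi},\quad \omega=\frac{2\pi}{N}\left\lfloor\frac{N\omega_*}{2\pi}\right\rfloor+\frac{\pi\nu}N.
$$
Then $\omega/\pi$ is a quadratic irrational, $\sin lN\omega=\sin\pi l\nu$, and both $\pi N\nu$ and $N\sin N\omega$ tend to $\sqrt3\,c/2$.

Let $l\ge1/(2\nu)$, and let $i\ge1$ be the integer nearest to $l\nu$; then $l\nu\ge i/2$. The golden mean satisfies ${\rm dist}(i\xi,\Z)\ge1/(3i)$, hence
$$
l\,|l\nu-i|=l\nu\,|l-ia-i\xi|\ge\frac{l\nu}{3i}\ge\frac16.
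$$
Since $|\sin\pi l\nu|\ge2|l\nu-i|$, the first item holds with $n_0=N/(2\nu)$. For these $l$ we also obtain $m_{lN}=O(1/N)$. If $2\le l<1/(2\nu)$ then $l\sin\pi l\nu\ge2l^2\nu\ge8\nu$, and so, for large $N$,
$$
|m_{lN}|\le\frac{c+o(1)}{8N\nu}=\frac{\pi}{4\sqrt3}+o(1)<\frac12.
$$
These bounds use only that $\alpha\to\alpha_*$ and $\beta\to\beta_*$.

Now let $\alpha(t)=\alpha_*+t/N$, and define $\beta(t)$ by (\ref{pyth}). Then $d(N\beta)/dt=-\tan\alpha/\tan\beta$. Along a subsequence of $N$, the curves $(X,Y)=(N\alpha(t),N\beta(t))$ on the torus $(\R/2\pi\Z)^2$ converge, uniformly on bounded intervals, to a line of slope $-\zeta$. This line is dense, so it contains segments arbitrarily close to the segment
$$
(\pi/3+s,\ \pi/2-\zeta s),\qquad|s|\le s_0.
$$
If $s_0$ is small then $|\sin(X\pm Y)|>1/3$ on the latter segment, and $\sin X\sin Y-\sqrt3/2$ is negative at its first end and positive at the second one. Since $m_N=(2/\sqrt3)\sin X\sin Y+o(1)$, a sufficiently close segment of the line provides the desired $I$. \proofend


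\section{From a table to its caustic} \label{caus}

In the coordinates $(\varphi,P)$ on the space of lines $x\cdot\nn(\varphi)=P$, the billiard map of the table with support function $h$ is
$$
(\psi-\delta,\ h\cos\delta-h'\sin\delta)\mapsto(\psi+\delta,\ h\cos\delta+h'\sin\delta).
$$
This map is exact symplectic. If $h$ is $C^{r+1}$-close to $1$ then, on a compact annulus around $P=\cos\omega$, it is $C^r$-close to the twist map $(\varphi,P)\mapsto(\varphi+2\arccos P,P)$.

We use Moser's invariant curve theorem \cite{Mo}, with the regularity of the curve as in \cite{He1,Sa}. It states that an exact symplectic $C^\infty$ map, sufficiently close to an integrable twist map in a norm of finite order, has a $C^\infty$ invariant circle on which it is smoothly conjugate to a given Diophantine rotation from the interior of the twist interval. The circle and the conjugacy tend to the unperturbed ones in $C^r$ as the perturbation tends to zero, and the order of the norm depends only on $r$ and on the Diophantine exponent. An invariant circle $P=p(\varphi)$ that is $C^2$-close to a positive constant is the set of tangent lines of a caustic. Thus we have the following statement.

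\begin{proposition} \label{kam}
There is an integer $k_0$ with the following property. Let $\omega\in(0,\pi/2)$ with $\omega/\pi$ of constant type, and let $\kappa>0$. If $h\in C^\infty$ and $\|h-1\|_{C^{k_0}}$ is small enough, depending on $\omega$ and $\kappa$, then the table $h$ has a caustic $p$ with monodromy $\omega$ such that $p,\chi\in C^\infty$ and
$$
\|p-\cos\omega\|_{C^{10}}+\|\chi-\id\|_{C^{10}}<\kappa.
$$
\end{proposition}

There is only one caustic with monodromy $\omega$ near the circle $p=\cos\omega$. Indeed, if the graphs of two such support functions meet, they share a dense orbit and coincide. If they are disjoint then, by the twist property, one of the two circle maps is strictly greater than the other, and these maps cannot have the same irrational rotation number.

From now on, $k\ge\max(k_0,12)$ is fixed, and $N,\omega,\alpha,\beta$ are as in Lemma \ref{choice}. The letter $C$ denotes constants that depend only on $k$ and on $\alpha_*,\beta_*$, whereas $C_N$ may depend on $N$ as well. We shall require finitely many times that $N$ be large compared with $C$.

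Let ${\cal X}_N$ be the set of smooth even $2\pi/N$-periodic functions with mean value $1$. If $h\in{\cal X}_N$ and $|h|_{k+2}$ is small, Proposition \ref{kam} provides a caustic $p$, and $h=S_\lambda p$ for some $\lambda$. By uniqueness, $p$ is even and $2\pi/N$-periodic. A conjugacy to an irrational rotation is unique up to a shift, so $\chi-\id$ is $2\pi/N$-periodic too.

The following estimate is the core of the construction.

\begin{proposition} \label{loss}
Let $N$ be large. If $h\in{\cal X}_N$ and $|h|_{k+2}$ is small enough, depending on $N$, then
\begin{gather}
|p|_k\le\frac CN\,|h|_{k+2}+C_N\,|h|_2,\label{high}\\
|p-L_\omega^{-1}h|_2\le C_N\,|h|_{k+2}^2,\label{low}\\
\|p-\cos\omega\|_{C^{k-1}}+|\lambda-\lambda(\cos\omega,\omega)|\le C_N\,|h|_{k+2}.\label{size}
\end{gather}
\end{proposition}

\proof We may assume that $\kappa$ in Proposition \ref{kam} is as small as we wish, depending on $N$. Write $p=\rho+f$, where $\rho$ is the mean value of $p$.

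By (\ref{monod}), the mean value of $\delta\circ\Psi$ is $\omega$, so $\delta$ takes the value $\omega$. Evaluating $G$ at such a point gives $\lambda=\lambda(\rho,\omega)+O(\|f\|_{C^0})$. Lemma \ref{linear} with $j=4$ now shows that $\rho=\cos\omega+O(\|f\|_{C^6})$ and $|h-L_\omega f|_4\le C\|f\|_{C^6}^2$. Since $\omega/\pi$ is of constant type, $L_\omega^{-1}$ multiplies the $n$th harmonic by at most $C_Nn^2$. Therefore
\begin{equation} \label{quad}
|p-L_\omega^{-1}h|_2\le C_N\|f\|_{C^6}^2,\qquad |p|_0\le C_N|h|_2+C_N\kappa\,|p|_k.
\end{equation}

For a function $y(\theta)$, write $\Delta y=y(\theta+\omega)-y(\theta-\omega)$. This operator multiplies the $n$th harmonic by $2i\sin n\omega$. Consider the $2\pi/N$-periodic function
\begin{equation} \label{y}
y(\theta)=\chi'(\theta)^{k+1}\,p^{(k)}(\chi(\theta)).
\end{equation}
The monodromy condition (\ref{monod}) implies that $\chi'(\theta\pm\omega)=(1\pm w\circ\Psi)\,\Psi'$. Hence (\ref{topterm}) becomes
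\begin{equation} \label{key}
\Delta y=J\cdot\big(h^{(k+1)}-Q_k\big)\circ\Psi,\qquad J=2\,(\Psi')^{k+1}\sin(\delta\circ\Psi).
\end{equation}
For small $\kappa$, the function $J$ is $C^1$-close to $2\sin\omega$, and $\Psi'$ is close to $1$. By Lemma \ref{gain},
$$
|\Delta y|_1\le C\,(|h|_{k+2}+|p|_k).
$$
By the first item of Lemma \ref{choice}, the part of $y$ that consists of the harmonics with $|n|\ge n_0$ has norm at most $\frac{3}{2N}|\Delta y|_1$. For $|n|<n_0$, we change the variable:
$$
\hat y(n)=\frac1{2\pi}\int_0^{2\pi}p^{(k)}(\varphi)\,\chi'(\chi^{-1}(\varphi))^k\,e^{-in\chi^{-1}(\varphi)}\,d\varphi.
$$
This differs from $(in)^k\hat p(n)$ by at most $C_N\kappa|p|_k$. Altogether,
$$
\frac12|p|_k\le\|y\|\le\frac CN\,(|h|_{k+2}+|p|_k)+C_N|p|_0+C_N\kappa\,|p|_k.
$$
Substitute the second inequality (\ref{quad}). If we first choose $N$ large and then $\kappa$ small, the terms with $|p|_k$ on the right are absorbed on the left, and (\ref{high}) follows. Since $\|f\|_{C^{k-1}}\le C|p|_k$, the remaining claims follow from (\ref{high}), (\ref{quad}), and the above estimates of $\rho$ and $\lambda$. \proofend


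\section{Closing up} \label{close}

Let $h$ and $p$ be as in Proposition \ref{loss}, and let $t\in I$. Set
$$
p_1=S_{\lambda_{01}}p,\qquad F_t(h)=S_{\lambda_{12}}p_1,
$$
where $\lambda_{01}=\lambda(\cos\omega,\alpha(t))$, and $\lambda_{12}$ is chosen so that the mean value of $F_t(h)$ is $1$. This choice exists and is unique, because $p_1$ is close to $\cos\beta<1$ and $S_\lambda p_1$ increases with $\lambda$. Then $F_t(h)\in{\cal X}_N$, and a fixed point of $F_t$ gives a Poritsky triple $(p,p_1,h)$.

\begin{lemma} \label{map}
If $N$ is large and $|h|_{k+2}$ is small then, for all $t\in I$,
\begin{gather}
|F_t(h)|_{k+2}\le\frac12\,|h|_{k+2}+C_N\,|h|_2,\label{Fhigh}\\
|F_t(h)-L_\beta L_\alpha L_\omega^{-1}h|_2\le C_N\,|h|_{k+2}^2.\label{Flow}
\end{gather}
The Fourier coefficients of $F_t(h)$ are continuous in $t$ and in $h\in H^{k+2}$.
\end{lemma}

\proof Let $E=|h|_{k+2}$. By (\ref{size}) and Lemma \ref{linear},
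$$
p_1=\cos\beta+L_\alpha(p-\cos\omega)+O(E^2)\quad\hbox{in } C^4.
$$
Apply Lemma \ref{linear} to $p_1$, with $j=2$. The intermediate value theorem shows that $\lambda_{12}=\lambda(\cos\beta,\beta)+O(E)$, and then $|F_t(h)-L_\beta L_\alpha p|_2=O(E^2)$. Together with (\ref{low}), this gives (\ref{Flow}).

Both string constructions are nearly circular. By Lemma \ref{gain}, applied twice, $|F_t(h)|_{k+2}\le C|p|_k$. Now (\ref{high}) implies (\ref{Fhigh}) for large $N$.

The functions $p$ and $\chi-\id$ are bounded in $C^{10}$. By the Arzel\`a--Ascoli theorem and the uniqueness of the caustic, $p\in C^9$ depends continuously on $h$. The two string constructions and $\lambda_{12}$ are then continuous by the implicit function theorem. \proofend

In what follows, $N$ is fixed and the symbols $O$ and $o$ refer to $\eps\to0$; they are uniform in $t\in I$. Set $\eps_0=\eps N\sin\omega/\sin N\omega$.

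\begin{theorem} \label{finite}
For every sufficiently small $\eps>0$, there exist $t\in I$, an even $2\pi/N$-periodic function $p\in H^k$, and numbers $\lambda_{01},\lambda_{12},\lambda_{02}$ such that
\begin{equation} \label{triple}
S_{\lambda_{02}}p=S_{\lambda_{12}}S_{\lambda_{01}}p.
\end{equation}
This function $h$ has mean value $1$, and its coefficient of $\cos N\psi$ is $\eps$. The caustic $p$ of $h$ has monodromy $\omega$, with $\chi\to\id$ in $C^9$. The differences between $p\in H^k$, $\lambda_{ij}$ and their values for the circles with angles $\alpha(t),\beta(t),\omega$ are $O(\eps)$, and
\begin{equation} \label{expand}
p={\rm const}+\eps_0\cos N\varphi+o(\eps)\quad\hbox{in } C^{10}.
\end{equation}
\end{theorem}

\proof Let $A=N^{k+2}+2C_N(N^2+1)$, with $C_N$ from (\ref{Fhigh}). For $M\ge2$, let $\Pi_M$ be the orthogonal projection on the span of $\cos lN\psi$, $2\le l\le M$. Let $K_M$ be the compact convex set of functions $v$ in this span such that
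$$
|v|_{k+2}\le A\eps,\qquad|v|_2\le\eps.
$$
For $(v,t)\in K_M\times I$, set $h=1+\eps\cos N\psi+v$. Then $|h|_{k+2}\le(N^{k+2}+A)\eps$, so Lemma \ref{map} applies for small $\eps$, uniformly in $M$.

Let $\tilde v=\Pi_MF_t(h)$, and let $\tilde\eps$ be the coefficient of $\cos N\psi$ in $F_t(h)$. By (\ref{Fhigh}) and the choice of $A$, one has $|\tilde v|_{k+2}\le A\eps$. By (\ref{Flow}) and the second item of Lemma \ref{choice},
\begin{equation} \label{brouwer}
|\tilde v|_2\le\frac12|v|_2+O(\eps^2),\qquad\tilde\eps=m_N(t)\,\eps+O(\eps^2).
\end{equation}
In particular, $\tilde v\in K_M$. Let $\tilde t$ be the point of $I$ nearest to $t+\eps-\tilde\eps$. By Brouwer's theorem, the map $(v,t)\mapsto(\tilde v,\tilde t)$ has a fixed point $(v_M,t_M)$. According to (\ref{brouwer}), $\tilde\eps<\eps$ for $t=t_-$ and $\tilde\eps>\eps$ for $t=t_+$. Hence $t_M$ is an interior point of $I$, and $\tilde\eps=\eps$. Also $|v_M|_2=O(\eps^2)$.

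For the respective table $h_M$, the difference $F_{t_M}(h_M)-h_M$ contains only harmonics of order greater than $MN$, and it is bounded in $H^{k+2}$. So it tends to zero uniformly as $M\to\infty$. The caustics $p_M$ are bounded in $H^k$ by (\ref{high}). Pass to a subsequence along which $t_M$ and the three string parameters converge, $p_M$ converges weakly in $H^k$, and $\chi_M$ converges in $C^9$. The limit satisfies (\ref{triple}) and (\ref{monod}), and it inherits all the bounds, since they are uniform in $M$.

Finally, (\ref{low}) and the bound on $|v_M|_2$ give $|p-\eps_0\cos N\varphi|_0=O(\eps^2)$. Since $|p|_k=O(\eps)$ and $k\ge12$, interpolation yields $|p-\eps_0\cos N\varphi|_{11}=o(\eps)$, and (\ref{expand}) follows. \proofend


\section{Smoothness} \label{smooth}

In Theorem \ref{finite}, the numbers $N$ and $\eps$ depend on $k$, so a separate argument is needed to show that $p\in C^\infty$.

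Let $\delta_{01},\delta_{12},\delta_{02}$ be the angle functions of the three string constructions in (\ref{triple}). Start at a point of $\g_2$, follow a tangent segment to $\g_1$, and then follow a tangent segment to $\g_0$. There are four ways to do so. In the parameter $\theta$, they are given by the circle diffeomorphisms
$$
g=\chi^{-1}\circ(\id\pm\delta_{01})\circ(\id\pm\delta_{12})\circ\Psi,
$$
which we denote by $g_1,\ldots,g_4$. For concentric circles, these maps are rotations.

\begin{lemma} \label{nonflat}
If $N$ is large and $\eps$ is small then, for each $i$, the functions $g_i''$ and $g_i'''$ have no common zeros.
\end{lemma}

\proof By (\ref{expand}) and Lemma \ref{linear}, applied to $p$ with $j=8$ and to $S_{\lambda_{01}}p$ with $j=6$,
$$
\delta_{ij}={\rm const}+\eps_0\,d_{ij}\cos N\psi+o(\eps)\quad\hbox{in }C^6.
$$
Here the constants differ from $\alpha,\beta,\omega$ by $O(\eps)$, one has $|d_{ij}|\le C$, and
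$$
d_{02}=\frac{N^{-1}\sin N\omega-\cos N\omega\,\tan\omega}{\cos\omega\,\tan^2\omega}.
$$
Set $D=d_{02}/\sin N\omega$. The third item of Lemma \ref{choice} implies that $|D|\ge N/C$.

By (\ref{monod}), $\Delta(\chi-\id)=2\,\delta_{02}\circ\Psi-2\omega$. Since $\Psi\to\id$ in $C^9$, and $\Delta^{-1}$ is bounded from $H^6$ to $H^5\subset C^4$ on functions of mean zero, we obtain, in $C^4$,
\begin{align*}
\chi&=\theta+{\rm const}+\eps_0D\sin N\theta+o(\eps),\\
\Psi&=\theta+{\rm const}+\eps_0D\cos N\omega\,\sin N\theta+o(\eps),
\end{align*}
with constants that tend to zero. Taking the composition, we find that $g=\theta+{\rm const}+\eps_0W(\theta)+o(\eps)$ in $C^3$, where
$$
W=D\cos N\omega\,\sin N\theta\pm d_{12}\cos N\theta\pm d_{01}\cos N(\theta\pm\beta)-D\sin N(\theta\pm\alpha\pm\beta).
$$
This is a linear combination of $\cos N\theta$ and $\sin N\theta$. By the third item of Lemma \ref{choice}, its coefficient of $\cos N\theta$ is at least $|D|/3-2C\ge1$ in absolute value. Hence $|W''|+|W'''|\ge1$ everywhere, and the claim follows. \proofend

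The next lemma rests on the following observation. The small divisors amplify only a sparse set of harmonics, whereas composition with $g_i$ spreads each harmonic over many others.

\begin{lemma} \label{boot}
Let $g_i$ be $C^3$ diffeomorphisms such that $g_i''$ and $g_i'''$ have no common zeros. Let $c_i,b_\pm\in C^2$, $z\in H^1$, and $Y\in L^2$. Assume that these functions and $g_i-\id$ are $2\pi/N$-periodic, that $\max|b_+|+\max|b_-|\le N/10$, and that
\begin{equation} \label{lineq}
(\Delta Y)'=\sum_{i=1}^4c_i\cdot Y\circ g_i+b_+\,Y(\theta+\omega)+b_-\,Y(\theta-\omega)+z.
\end{equation}
Then $Y\in H^1$.
\end{lemma}

\proof In this proof the implied constants depend on all the data. Write the right hand side of (\ref{lineq}) as $UY+BY+z$, where $UY$ is the sum over $i$. The operators $U$ and $B$ are bounded on $L^2$ and on $H^1$, hence on $H^\sigma$ for $0\le\sigma\le1$.

Let $\Lambda$ multiply the $n$th harmonic by $\mu_n=-1/(2n\sin n\omega)$ if $n\in N\Z$ and $|n|\ge n_0$, and by $\mu_n=0$ otherwise. Then $|\mu_n|\le3/(2N)$. Since $\omega/\pi$ is of constant type, the points $n\omega/\pi$ with $2^j\le n<2^{j+1}$ are separated modulo $1$, from each other and from $0$, by a constant times $2^{-j}$. So the sum of $\mu_n^2$ over these $n$ is bounded uniformly in $j$, and
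\begin{equation} \label{sparse}
\sum_{n\ne0}\mu_n^2\,|n|^{-1/12}<\infty.
\end{equation}

Equation (\ref{lineq}) implies that $Y-\Lambda(UY+BY+z)$ is a trigonometric polynomial. The operator $\Lambda B$ has norm less than $1/2$ on $L^2$, and also on $H^1$ with the norm $\|f'\|+K\|f\|$, where $K$ is large. Therefore $(1-\Lambda B)^{-1}$ is bounded on $H^\sigma$ for $0\le\sigma\le1$. It is thus enough to prove that
$$
Y\in H^\sigma\ \Longrightarrow\ \Lambda UY\in H^{\sigma+1/4}\qquad\hbox{for }0\le\sigma\le3/4,
$$
and to use this four times.

Let $Y\in H^\sigma$. Then $UY+BY+z\in H^\sigma$. By (\ref{sparse}) and the Cauchy--Schwarz inequality,
\begin{equation} \label{wiener}
\sum_{n\ne0}|n|^{\sigma-1/24}\,|\hat Y(n)|<\infty.
\end{equation}
The $l$th Fourier coefficient of $c_i\cdot Y\circ g_i$ equals $\sum_n\hat Y(n)\,T_{nl}$, where
$$
T_{nl}=\frac1{2\pi}\int_0^{2\pi}c_i(\theta)\,e^{\sqrt{-1}\,(ng_i(\theta)-l\theta)}\,d\theta.
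$$
Let $l\ne0$ and $r=1/(2\max g_i')$. If $|n|<r|l|$ then the derivative of the phase is at least $|l|/2$ in absolute value, and two integrations by parts give $T_{nl}=O(l^{-2})$. Since $Y\in L^2$, these terms contribute $O(|l|^{-3/2})$.

To treat the other terms, divide the circle into finitely many arcs, on each of which either $|g_i''|$ or $|g_i'''|$ is bounded away from zero. Van der Corput's lemma (\cite{St}, Chapter VIII) bounds an oscillatory integral with a fixed $C^1$ amplitude by $O(R^{-1/j})$ if the $j$th derivative of the phase, $j\ge2$, is at least $R$ in absolute value. So $T_{nl}=O(|n|^{-1/3})$, uniformly in $l$. By (\ref{wiener}), the terms with $|n|\ge r|l|$ contribute $O(|l|^{-\sigma-7/24})$.

Thus the $l$th Fourier coefficient of $UY$ is $O(|l|^{-\sigma-7/24})$, and $|\Lambda UY|_{\sigma+1/4}^2$ is bounded by a multiple of the sum (\ref{sparse}). \proofend

\begin{proposition} \label{infty}
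If $N$ is large and $\eps$ is small, then the function $p$ of Theorem \ref{finite} is infinitely smooth.
\end{proposition}

\proof Assume that $p\in H^{k+m}$ for an integer $m\ge0$; we shall show that $p\in H^{k+m+1}$.

The angle functions belong to $C^{k+m-1}$, and so does the circle map $(\id+\delta_{02})\circ(\id-\delta_{02})^{-1}$, which is conjugated to a rotation by $\chi$. By the Herman--Yoccoz theorem \cite{Yo}, if a $C^r$ circle diffeomorphism, $r\ge3$, has rotation number of constant type, then its conjugacy to the rotation is a $C^{r-2}$ diffeomorphism. Since $k\ge12$, the maps $\chi,\Psi,g_i$ belong to $C^{m+9}$.

Apply Lemma \ref{top} to the two string constructions on the right of (\ref{triple}), with the indices $k$ and $k+1$. We see that $h\in H^{k+m+2}$ and that, modulo $H^{m+1}$, the function $h^{(k+2)}$ is a linear combination of the four functions
$$
p^{(k)}\circ(\id\pm\delta_{01})\circ(\id\pm\delta_{12}),
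$$
with coefficients in $C^{m+9}$.

Now turn to the left of (\ref{triple}). Identity (\ref{key}) holds for the function $y\in H^m$ defined by (\ref{y}), and $h^{(k+1)}-Q_k\in H^{m+1}$. The expression $Q_k'$ has weight at most $k-2$. Therefore, modulo $H^{m+1}$, it equals $B_+P^k_++B_-P^k_-$, where $B_\pm$ are expressions of weight zero. In particular, $B_\pm\in C^{m+9}$ and $|B_\pm|\le C$.

Differentiate (\ref{key}), and express $p^{(k)}$ in terms of $y$. We obtain equation (\ref{lineq}) for $y$, with $z\in H^{m+1}$, with $c_i,b_\pm\in C^{m+2}$, and with
$$
b_\pm=-\frac{J\,\Psi'\cdot B_\pm\circ\Psi}{\chi'(\theta\pm\omega)^{k+1}}.
$$
The functions $b_\pm$ do not depend on $m$, and $|b_\pm|\le C\le N/20$.

Differentiate $m$ more times. The function $Y=y^{(m)}\in L^2$ satisfies (\ref{lineq}) with the same $b_\pm$ and $g_i$, with the coefficients $c_i\,(g_i')^m\in C^2$, and with a new $z\in H^1$. By Lemmas \ref{nonflat} and \ref{boot}, $Y\in H^1$. Hence $y\in H^{m+1}$, and so $p\in H^{k+m+1}$. The conditions on $N$ and $\eps$ do not involve $m$, which completes the induction. \proofend


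\section{Must the table be an ellipse?} \label{must}

We can now answer Khanin's question.

\begin{theorem} \label{main}
Every $C^\infty$ neighborhood of a triple of distinct concentric circles contains uncountably many pairwise non-similar triples of nested ovals $\g_0,\g_1,\g_2$ such that $\g_0$ and $\g_1$ are caustics of $\g_2$, the oval $\g_0$ is a caustic of $\g_1$, and none of the three ovals is an ellipse or a circle.
\end{theorem}

\proof Scale the outer radius to $1$, and change the other two radii slightly so that $\tan\alpha_*/\tan\beta_*$ is irrational. Choose $k\ge\max(k_0,12)$ so large that the given neighborhood contains all smooth triples that are sufficiently $C^{k-1}$-close to these circles. Then choose $N$ large, and finally $\eps$ small.

Let $\g_0,\g_1,\g_2$ have the support functions $p$, $S_{\lambda_{01}}p$, and $h$ from Theorem \ref{finite}. By Propositions \ref{infty} and \ref{string}, these curves are ovals. By (\ref{triple}), they form a Poritsky triple. By Theorem \ref{finite} and Lemma \ref{gain}, this triple lies in the given neighborhood.

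All three ovals are invariant under the rotation through $2\pi/N$ about the origin, and $N\ge3$. If one of them were an ellipse or a circle, its support function would be constant. Then $h$ would be constant as well, by Example \ref{circle}, but its coefficient of $\cos N\psi$ is $\eps\ne0$.

The amplitude of the $N$th harmonic of a support function, divided by its mean value, is invariant under similarities. Hence different values of $\eps$ give non-similar triples. \proofend

\begin{remark}
{\rm The radii in Theorem \ref{main} are arbitrary, so both caustics may be taken as close to the boundary of the table as one wishes. Our proof gives no analyticity, and we do not know whether there is a Poritsky triple of real analytic ovals other than ellipses and circles.}
\end{remark}

Three nested curves are described by three functions, and the caustic relations impose three functional equations on them. For four curves there are six equations, and the construction above does not apply. We expect that one more caustic restores Poritsky's theorem.

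\begin{conjecture} \label{four}
If each of four nested ovals is a caustic of all the larger ones, then these ovals are confocal ellipses or concentric circles.
\end{conjecture}


\end{document}
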